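\documentclass[12pt]{amsart}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem*{thm*}{Main Theorem}
\newtheorem*{ques*}{Question}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\lP}{\mathbb{P}}
\newcommand{\lL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\fO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\hM}{\widehat{\mathcal{M}}}
\newcommand{\tO}{\widetilde{\mathrm{O}}}
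\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[Derived equivalences of elliptic K3 surfaces]{\rm Derived equivalences of elliptic K3 surfaces, Cremona transformations, and the completed Grothendieck ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that derived equivalent elliptic K3 surfaces of Picard number at least three have the same class in the completed Grothendieck ring of varieties with rational coefficients. This includes all K3 surfaces of Picard number at least five. When the content of the N\'eron--Severi form is one or a prime power, the equality holds integrally and in Picard number two as well, and the two surfaces are exchanged by a Cremona transformation.
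\end{abstract}

\maketitle

\section*{Introduction}
A Cremona transformation $f$ of $\lP^N$ contracts finitely many hypersurfaces, and so does its inverse. Over $\C$ the two collections match up to birational equivalence when $N\le3$ \cite{LS24}. In dimension four they need not. Hassett and Lai \cite{HL18} found a transformation of $\lP^4$ which contracts a hypersurface ruled over a K3 surface $R$ of degree $12$, while its inverse contracts one ruled over a different K3 surface $\hat R$. We say that such a map \emph{exchanges} $R$ and $\hat R$; see \S\ref{subsect:notation} for the definition in any dimension. The two surfaces are derived equivalent, and Hassett and Lai asked whether derived equivalences of K3 surfaces arise from Cremona transformations in general.

Their map also shows that $[R]-[\hat R]$ is killed by the class $\lL$ of the affine line in the Grothendieck ring $K_0(Var/\C)$. The first relation of this kind is due to Borisov \cite{Bor18}. Kuznetsov and Shinder \cite{KS18} conjectured that derived equivalent simply connected varieties always have the same class once $\lL$ is inverted. This fails for hyperk\"ahler manifolds of higher dimension \cite{Mei}, as does its analogue for abelian varieties \cite{Efi18,IMOU20}. For K3 surfaces, the examples in \cite{HL18,IMOU20,KS18} rest on special projective models of small degree. Shinder and Zhang \cite{SZ20} treated elliptic surfaces of multisection index five, and Lin and Shinder \cite{LS24,LS25} obtained Cremona transformations from the same geometry.

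To get past small degrees we allow projective spaces of any dimension. We also compare classes in the ring $\hM_\C$ where motivic integrals take their values, the completion of $K_0(Var/\C)[\lL^{-1}]$ with respect to dimension.

\begin{ques*}
Let $R$ and $\hat R$ be derived equivalent K3 surfaces. Are they exchanged by a Cremona transformation of some $\lP^N$? Do they have the same class in $\hM_\C$?
\end{ques*}

We address this for \emph{elliptic} K3 surfaces, meaning projective ones with a genus one fibration; no section is required. The \emph{content} of $R$ is
\[
	n(R)=\gcd\{D^2/2: D\in\NS(R)\}.
\]
Write $\hM^\Q_\C$ for the completed ring with rational coefficients.

\begin{thm*}
Let $R$ be a complex elliptic K3 surface and $\hat R$ any K3 surface derived equivalent to it.
\begin{enumerate}
\item Suppose that $n(R)$ is one or a prime power. Then $R$ and $\hat R$ are exchanged by a Cremona transformation, and $[R]=[\hat R]$ in $\hM_\C$.
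\item Suppose that $R$ has Picard number at least three. Then $[R]=[\hat R]$ in $\hM^\Q_\C$.
\end{enumerate}
\end{thm*}

Every K3 surface of Picard number at least five is elliptic, so (2) applies to all of them. Part (1) puts no bound on the multisection index, and it applies along infinitely many divisors in each moduli space of polarized K3 surfaces. The method also shows that derived equivalent surfaces which are neither K3 nor abelian always have the same class in $\hM_\C$ (Corollary~\ref{cor:surfaces}).

This is a partial answer to the Question. It omits K3 surfaces without an elliptic fibration, including those of Picard number one. It omits Picard number two when $n(R)$ has several prime factors. We also make no claim that the identities hold before completion.

The identities come from Siegel's mass formula. It expresses the class of a stack of bundles on a curve through the zeta function of the curve, and in the completed ring this expression determines the class of the curve. A derived equivalence of genus one curves identifies such stacks outside substacks of arbitrarily high codimension. This handles partners which are relative Jacobians, and under the hypothesis of (1) there are no others. In (2) other partners occur, and we reach them by an inclusion--exclusion formula for torsors of coprime orders.

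Section~\ref{sect:setup} collects preliminary material, and the Cremona transformations are built in Section~\ref{sect:const}. Section~\ref{sect:DE} describes the partners of an elliptic K3 surface. Parts (1) and (2) of the Main Theorem are proved in Sections~\ref{sect:Groth} and~\ref{sect:content} respectively.

\section{Motivic invariants and curves of genus one}\label{sect:setup}
\subsection{Terminology and notation}\label{subsect:notation}
All ground fields contain $\C$. To a birational map $f:Y\dashrightarrow Y'$, Lin and Shinder \cite{LS24} attach an element $c(f)$ of the free abelian group on birational classes. It is the sum of the exceptional prime divisors of $f^{-1}$ minus the sum of those of $f$, and it is additive under composition. If $f$ restricts to an isomorphism $U\simeq U'$, then $c(f)$ is the sum of the prime divisors in $Y'\smallsetminus U'$ minus the sum of those in $Y\smallsetminus U$. A Cremona transformation $f$ of $\lP^N$ \emph{exchanges} two surfaces $X$ and $\hat X$ if
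\[
	c(f)=[\hat X\times\lP^{N-3}]-[X\times\lP^{N-3}].
\]
For non-isomorphic K3 surfaces the two terms are distinct. In that case $f$ contracts a hypersurface birational to $X\times\lP^{N-3}$, its inverse contracts one birational to $\hat X\times\lP^{N-3}$, and all other exceptional divisors cancel.

For a field $K$ put $\M_K=K_0(Var/K)[\lL^{-1}]$. Let $F_e\subset\M_K$ be spanned by the classes $[Y]\lL^{-i}$ with $\dim Y-i\le e$, and set
\[
	\hM_K=\varprojlim_{e\to-\infty}\M_K/F_e,\qquad
	\hM_K^\Q=\varprojlim_{e\to-\infty}(\M_K/F_e)\otimes\Q.
\]
We keep the notation $F_e$ for the induced filtrations.

A quotient stack $[Y/\mathrm{GL}_k]$ has the class $[Y][\mathrm{GL}_k]^{-1}\in\hM_K$. This extends additively to stacks stratified by countably many such quotients whose dimensions tend to $-\infty$ \cite{BD07}. A stack of dimension $e$ has its class in $F_e$. Passing to a vector bundle stack of relative dimension $k$ multiplies the class by $\lL^k$. A representable morphism whose geometric fibers are single points preserves the class.

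\subsection{Two lemmas on the completion}
Both lemmas hold with integral or with rational coefficients, and we state them for $\hM$.

\begin{lemma}\label{spread}
Let $B$ be a $K$-variety, $\cX_1,\ldots,\cX_k$ quotient stacks of finite type over $B$, and $a_i\in\Z$. If $\sum a_i[(\cX_i)_b]=0$ in $\hM_{K(b)}$ for every scheme point $b\in B$, then $\sum a_i[\cX_i]=0$ in $\hM_K$.
\end{lemma}
\begin{proof}
The classes $[\mathrm{GL}_j]$ are units, so we may assume that the $\cX_i$ are varieties. Fix $e$. At a generic point of $B$ the sum lies in $F_e$. This assertion involves finitely many varieties and scissor relations, which spread out over an open subset of $B$. The part of $\sum a_i[\cX_i]$ over that subset therefore lies in $F_{e+\dim B}$. By Noetherian induction so does the whole sum, and $e$ was arbitrary.
\end{proof}

The zeta function $Z_Y(T)=\sum_{j\ge0}[\Sym^jY]T^j$ satisfies $Z_{Y\times\mathbb{A}^1}(T)=Z_Y(\lL T)$ \cite[Lemma~4.4]{Got01}. It therefore extends to a homomorphism $x\mapsto Z_x(T)$ from $(\M_K,+)$ to $1+T\M_K[[T]]$. If $x\in F_e$, the coefficient of $T^j$ lies in $F_{je}$. This remains true after tensoring with $\Q$, because $Z_x=(Z_{mx})^{1/m}$. For $x\in F_1$ we put
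\[
	\zeta(x)=\prod_{k\ge2}Z_x(\lL^{-k})\in\hM_K.
\]

\begin{lemma}\label{log}
Let $x\in F_1\subset\M_K$. If $\zeta(x)=1$ or $Z_x(\lL^{-2})=1$ in $\hM_K$, then $x=0$ in $\hM_K$.
\end{lemma}
\begin{proof}
Suppose that $x\in F_e$ with $e\le1$. The $j$-th term of $Z_x(\lL^{-k})$ lies in $F_{j(e-k)}$, and $2(e-2)\le e-3$. Hence both expressions are congruent to $1+x\lL^{-2}$ modulo $F_{e-3}$. The hypothesis gives $x\in F_{e-1}$, and we repeat.
\end{proof}

\subsection{Bundles on a curve of genus one}\label{subsect:bundles}
Let $C$ be a smooth projective geometrically connected curve of genus one over $K$. Its \emph{index} $t$ is the least positive degree of a line bundle on $C$. The curve $\Pic^d(C)$ depends only on $d$ modulo $t$. For bundles $V$ and $W$ we have
\[
	\chi(V,W)=\rk V\deg W-\deg V\rk W.
\]
By Atiyah \cite{Ati57}, if $r$ and $d$ are coprime, the determinant identifies the moduli space of stable bundles of rank $r$ and degree $d$ with $\Pic^d(C)$.

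For a line bundle $\cN$ on $C$, let $\cB_C(r,\cN)$ be the fiber over $\cN$ of the determinant map from the stack of rank $r$ bundles to the Picard \emph{scheme}. It is smooth of dimension $-1$. We write $\cB_C^{ss}(r,\cN)$ for the semistable locus. If $W$ has Harder--Narasimhan factors $W_1,\ldots,W_k$ of decreasing slope, then the stratum containing $W$ has codimension
\[
	\delta(W)=\sum_{i<j}\chi(W_j,W_i).
\]
This is the usual formula. It is unchanged by fixing the determinant, since tensoring with $\Pic^0$ permutes the fibers of the determinant transitively. Every term is positive, so each proper nonzero quotient $Q$ of $W$ by a step of the filtration satisfies
\begin{equation}\label{codim}
	\delta(W)\ge\chi(Q,W)>0.
\end{equation}
In particular only finitely many strata have a given codimension, and $\cB_C(r,\cN)$ has a class in $\hM_K$.

Let $X\to B$ be a relatively minimal complex elliptic surface with generic fiber $C$. Its \emph{index} is that of $C$, and $J^d(X)\to B$ denotes the relatively minimal model of $\Pic^d(C)$. As $\Br\C(B)=0$, the index $t$ equals the order of $C$ as a torsor under its Jacobian. Thus $J^d(X)$ has index $t/\gcd(t,d)$.

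\section{Construction of the Cremona transformations}\label{sect:const}
We compare two linear spaces that parametrize the same exact sequences of bundles. Birational maps of this type were studied by Polishchuk \cite{Pol98,Pol22}, in connection with the Poisson structures of Feigin and Odesskii. What we need is the birational type of the exceptional hypersurfaces over a non-closed field.

\begin{thm}\label{thm:cremona}
Let $C$ be a curve of genus one and index $t$ over $K$, and let $d$ be prime to $t$. There are geometrically integral hypersurfaces $\Theta,\hat\Theta\subset\lP^N_K$, for some $N$, such that
\begin{enumerate}
\item $\lP^N\smallsetminus\Theta\simeq\lP^N\smallsetminus\hat\Theta$;
\item $\Theta$ is birational to $C\times\lP^{N-2}$;
\item $\hat\Theta\times\lP^3$ is birational to $\Pic^d(C)\times\lP^{N+1}$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:cremona}
Let $X\to\lP^1$ be a relatively minimal complex elliptic surface and $d$ prime to its index. Then a Cremona transformation exchanges $X$ and $J^d(X)$.
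\end{cor}

\subsection{Two projective spaces}
Choose $r\ge2$ with $rd\equiv1\pmod t$. Then choose a line bundle $\cN$ whose degree $m$ is prime to $r$ and greater than $2r$. Put $N=m(r-1)-1$ and $\cB=\cB_C(r,\cN)$.

\begin{lemma}\label{theta}
Let $V$ be a geometrically stable bundle of rank $r$ and determinant $\cN$. The maps $\fO^{r-1}\to V$ which drop rank at some point form a geometrically integral hypersurface
\[
	\Theta\subset\lP\Hom(\fO^{r-1},V)=\lP^N
\]
birational to $C\times\lP^{N-2}$.
\end{lemma}
\begin{proof}
Since $m>2r$, we have $h^0(V)=m$ and $H^1(V(-x-x'))=0$ for all points $x,x'$. The incidence variety
\[
	I=\{(x,[a],[f])\in C\times\lP^{r-2}\times\lP^N: f(a)(x)=0\}
\]
is the projectivization of a vector bundle on $C\times\lP^{r-2}$. It has dimension $N-1$ and maps onto $\Theta$. Two distinct pairs $(x,[a])$ and $(x',[a'])$ impose $2r$ independent conditions on $f$. So the complement of the diagonal in $I\times_\Theta I$ has dimension $2(r-1)+N-2r=N-2$. Hence $I\to\Theta$ is birational.
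\end{proof}

Let $\cX$ be the stack of bundles $W\in\cB$ equipped with a subbundle inclusion $\fO^{r-1}\subset W$. The quotient is isomorphic to $\cN$, uniquely up to a scalar, and $\Hom(\cN,\fO)=0$. Therefore
\[
	\cX=[\Ext^1(\cN,\fO^{r-1})/\Gm]\ \supset\ \lP\Ext^1(\cN,\fO^{r-1})=\lP^N.
\]
Let $\hat\Theta$ be the locus in this projective space where $W$ is not stable.

By Lemma~\ref{theta} over $\bar K$, the stable bundle in $\cB(\bar K)$ contains $\fO^{r-1}$ as a subbundle. So $\hat\Theta\ne\lP^N$. As $K$ is infinite, its complement has a $K$-point, and the stable bundle $V$ is defined over $K$. The stable locus of $\cB$ is then $B\Gm$. Describing its preimage in $\cX$ in two ways gives
\begin{equation}\label{complements}
	\lP\Hom(\fO^{r-1},V)\smallsetminus\Theta\ \simeq\ \lP\Ext^1(\cN,\fO^{r-1})\smallsetminus\hat\Theta.
\end{equation}

\subsection{Proofs of Theorem~\ref{thm:cremona} and its corollary}
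Parts (1) and (2) are (\ref{complements}) and Lemma~\ref{theta}. The variety in (\ref{complements}) is affine, so $\hat\Theta$ is nonempty and of pure codimension one.

View an extension class as an $(r-1)\times m$ matrix. If $H^1(W)\ne0$, there is a nonzero map $W\to\fO$. It is nonzero on $\fO^{r-1}$, so the matrix has rank less than $r-1$. Such matrices have codimension $m-r+2\ge2$. Away from them, $\cX$ is open in the vector bundle over $\cB$ with fibers $H^0(W)^{r-1}$, which has rank $N+1$. Hence each generic point of $\hat\Theta$ lies over a stratum with $\delta=1$.

Such a stratum has two factors $W_1,W_2$. The rank $s$ and the degree $e$ of $W_1$ satisfy
\[
	re-sm=1,\qquad 0<s<r.
\]
There is exactly one solution, and we call its stratum $\cS$. Since $t$ divides $m$, we have $e\equiv d\pmod t$.

Both $W_i$ have coprime rank and degree, so both are determined by the point $\det W_1$ of $\hat C=\Pic^e(C)\simeq\Pic^d(C)$. Their moduli spaces are fine, because $V$ is defined over $K$ and $\chi(V,W_i)=\pm1$. Moreover $\Ext^1(W_2,W_1)=0$ and $\dim\Hom(W_2,W_1)=1$. Thus $\cS$ is the classifying stack of the group scheme $G=\mathrm{Aut}(W_1\oplus W_2)$ over $\hat C$, whose generic fiber is $\mathbb{G}_a\rtimes\Gm^2$.

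It follows that $\hat\Theta$ is geometrically integral. Over a dense open subset it carries a $G$-torsor whose total space is open in a vector bundle of rank $N+1$ over $\hat C$. Torsors under $\mathbb{G}_a\rtimes\Gm^2$ over a field are trivial, which proves (3).

For the corollary take $K=\C(\lP^1)$, and spread (\ref{complements}) out over an open subset of $\lP^1$. We get a birational self-map $g$ of $\lP^1\times\lP^N$. The same fibers are removed on both sides, so $c(g)$ is the difference of the closures of $\hat\Theta$ and $\Theta$. By (2) and (3),
\[
	c(g\times\mathrm{id}_{\lP^3})=[J^d(X)\times\lP^{N+1}]-[X\times\lP^{N+1}].
\]
Conjugating by a birational map to $\lP^{N+4}$ does not change $c$.\qed

\section{Derived equivalences of elliptic K3 surfaces}\label{sect:DE}
Hassett and Tschinkel \cite{HT17} asked whether every partner of an elliptic K3 surface is a relative Jacobian. Meinsma and Shinder \cite[Theorem~1.2]{MS24} settled this in Picard number two. They show in particular that if $n(R)$ is one or a prime power, then every partner is $J^d(R)$ for some elliptic fibration on $R$ and some $d$ prime to its index. Here we treat all higher Picard numbers.

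\begin{thm}\label{thm:DE}
Let $R$ be a K3 surface of Picard number at least three, with an elliptic fibration of index $t$. Let $\hat R$ be derived equivalent to $R$.
\begin{enumerate}
\item If $n(R)$ is one or a prime power, then $\hat R\simeq J^d(R)$ for some $d$ prime to $t$.
\item In general, $\hat R$ has an elliptic fibration of index $t$ such that $J^d(R)$ and $J^d(\hat R)$ are derived equivalent for every $d\in\Z$.
\end{enumerate}
\end{thm}

\subsection{Isotropic Mukai vectors}
We use the following facts from \cite{Muk87,Orl97}; see also \cite{Huy16,Ma,MS24}. Two K3 surfaces are derived equivalent exactly when their transcendental lattices are Hodge isometric. Let
\[
	\Lambda=\Z\oplus\NS(R)\oplus\Z,\qquad (r,D,s)^2=D^2-2rs,
\]
be the algebraic part of the Mukai lattice $\widetilde H(R,\Z)$. Its discriminant group $A=\Lambda^*/\Lambda$ is identified with those of $\NS(R)$ and of the transcendental lattice $T(R)$. Let $\tO(\Lambda)$ be the group of isometries acting trivially on $A$. Its elements extend to $\widetilde H(R,\Z)$ by the identity on $T(R)$.

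For a primitive isotropic $v\in\Lambda$, let $M(v)$ be the K3 surface with second cohomology $v^\perp/\Z v$, computed in $\widetilde H(R,\Z)$. It depends only on the $\tO(\Lambda)$-orbit of $v$. If $v\cdot\Lambda=e\Z$, then $T(M(v))$ is the overlattice of $T(R)$ given by the subgroup $\langle v/e\rangle\subset A$. We call $v$ \emph{fine} if $e=1$. The partners of $R$ are the surfaces $M(v)$ with $v$ fine, and $R=M(w)$ for $w=(0,0,1)$.

Let $F$ be the fiber class, so that $F\cdot\NS(R)=t\Z$. For coprime $a,d>0$, the surface $M(0,aF,d)$ is a moduli space of stable sheaves of rank $a$ and degree $d$ on the fibers. By Atiyah's theorem,
\begin{equation}\label{jac}
	M(0,aF,d)\simeq J^d(R).
\end{equation}

\subsection{Local orbits}
A subscript $p$ denotes tensor product with $\Z_p$. For $E\in\NS(R)_p$ consider the unipotent elements of $\tO(\Lambda_p)$ given by
\[\begin{array}{rcl}
	\epsilon_E(r,D,s)&=&(r,\ D+rE,\ s+D\cdot E+rE^2/2),\\
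	\epsilon'_E(r,D,s)&=&(r+D\cdot E+sE^2/2,\ D+sE,\ s).
\end{array}\]
Let $\Gamma_p$ be the group they generate. It is normalized by the element $\sigma\in\tO(\Lambda)$ with $\sigma(r,D,s)=(s,D,r)$.

\begin{lemma}\label{local}
Let $v$ be fine. The orbit $\Gamma_pv$ contains a unit multiple of $w$ or of $\sigma w$. If $p\nmid n(R)$, it contains a unit multiple of $w$.
\end{lemma}
\begin{proof}
Write $v=(r,D,s)$. If $s$ is a unit, then $\epsilon'_{-D/s}(v)=sw$ because $v$ is isotropic. If $r$ is a unit, then likewise $\epsilon_{-D/r}(v)=r\,\sigma w$. If neither is a unit, some $D\cdot E$ is a unit since $v$ is fine. Then the last coordinate of $\epsilon_E(v)$ is a unit, and we are in the first case.

When $p\nmid n(R)$, choose $E$ with $E^2/2$ a unit. The last coordinate of $\epsilon_E(\sigma w)$ is then a unit, and the first case applies again.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:DE}}
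Write $\hat R=M(v)$ with $v$ fine. Let $S$ be the set of primes dividing $2|A|$. It contains the prime factors of $t$, since $F/t$ has order $t$ in $A$. By Witt cancellation, $\NS(\hat R)_\Q$ is isometric to $\NS(R)_\Q$, and hence isotropic.

\smallskip
\noindent\emph{Part} (1). At most one prime divides $n(R)$. So after replacing $v$ by $\sigma v$ if necessary, Lemma~\ref{local} gives units $\lambda_p$ with $\lambda_pw\in\Gamma_pv$ for every $p$.

Let $G=\Spin(\Lambda_\Q)$, and let $G_p\subset G(\Q_p)$ be the compact open subgroup of elements mapping to $\tO(\Lambda_p)$. Unipotent isometries lift to the spin group, so the image of $G_p$ contains $\Gamma_p$.

If $p\notin S$, then $\NS(R)_p$ is unimodular of rank at least three, and so it splits off a hyperbolic plane. Acting by $\mathrm{diag}(\lambda,\lambda^{-1})$ on this plane and on $\langle w,\sigma w\rangle$ gives an isometry of trivial spinor norm taking $w$ to $\lambda w$. Together with Lemma~\ref{local}, this shows that all fine vectors lie in one $G_p$-orbit.

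If $p\in S$, we use that $G_pv$ is open in the cone of nonzero isotropic vectors, which is a homogeneous space for $G$. Take $k$ large and set
\[
	u=(0,aF,d),\qquad a=\prod_{p\in S}p^k,\qquad d>0,\quad d\equiv\lambda_p\ (\mathrm{mod}\ p^k)\ \text{ for }p\in S.
\]
Then $\gcd(at,d)=1$, so $u$ is fine. For $p\in S$ it is close to $\lambda_pw$. Thus $u\in G_pv$ for every prime $p$.

By Witt's theorem some element of $\mathrm{SO}(\Lambda_\Q)$ takes $v$ to $u$. The stabilizer of $v$ contains $\mathrm{SO}(\NS(\hat R)_\Q)$, on which the spinor norm is surjective because the space is isotropic. So there is $\gamma\in G(\Q)$ with $\gamma v=u$. Choose $g_p\in G_p$ with $g_pv=u$, taking $g_p=\gamma$ for almost all $p$.

The stabilizer $H\subset G$ of $v$ is the semidirect product of a vector group with $\Spin(\NS(\hat R)_\Q)$. This is the spin group of an indefinite form of rank at least three, so $H(\Q)$ is dense in the finite adelic points of $H$ by strong approximation \cite[Theorem~7.12]{PR94}. Hence there is $h\in H(\Q)$ with $h\in\gamma^{-1}g_pG_p$ for all $p$. The element $\gamma h$ lies in every $G_p$, so it defines an element of $\tO(\Lambda)$ taking $v$ to $u$. Now (\ref{jac}) gives $\hat R\simeq J^d(R)$.

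\smallskip
\noindent\emph{Part} (2). Identify $T(\hat R)$ with $T(R)$ and $\NS(\hat R)$ with $(v^\perp\cap\Lambda)/\Z v$. By Lemma~\ref{local}, some element of $\tO(\Lambda_p)$ takes $w$ to a unit multiple of $v$. It induces an isometry
\[
	\varphi_p:\NS(R)_p\xrightarrow{\sim}\NS(\hat R)_p
\]
which is the identity on the $p$-part of $A$.

The isotropic lines in $\NS(\hat R)_\Q$ form a smooth quadric of positive dimension with a rational point, so it satisfies weak approximation. Choose a primitive isotropic $\hat F\in\NS(\hat R)$ close to a unit multiple of $\varphi_p(F)$ for each $p\in S$. Then $\hat F\cdot\NS(\hat R)=t\Z$, and $\hat F/t$ generates the same subgroup of $A$ as $F/t$.

A change of sign and reflections in $(-2)$-classes preserve these two properties. Using them, we may assume that $\hat F$ is the fiber class of an elliptic fibration \cite{Huy16}. Its index is $t$. We may take $d>0$, and we put $e=\gcd(t,d)$. By (\ref{jac}), the transcendental lattices of $J^d(R)$ and $J^d(\hat R)$ are the overlattices of $T(R)$ given by $\langle F/e\rangle$ and $\langle\hat F/e\rangle$. These subgroups coincide.\qed

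\medskip
\noindent{\bf Remark.} The hypothesis in (1) cannot be dropped. Let $n$ be a product of $k$ distinct odd primes and $3\le\rho\le10$. Take $R$ very general with N\'eron--Severi lattice $U\oplus\langle-2\rangle^{\rho-2}$ scaled by $n$. For a fine vector $(r,D,s)$, each prime factor of $n$ divides exactly one of $r$ and $s$. Every partition of these primes occurs, with $rs=n$. An element of $\tO(\Lambda)$ preserves the two parts or swaps them according to its determinant, as one sees by reducing modulo each prime. So $R$ has at least $2^{k-1}$ partners. The vectors $(0,aF,d)$ give only the trivial partition.

\section{Identities in the completed Grothendieck ring}\label{sect:Groth}
\begin{thm}\label{thm:curves}
Let $C$ be a curve of genus one over $K$ and $d$ prime to its index. Then $[C]=[\Pic^d(C)]$ in $\hM_K$.
\end{thm}

\subsection{The mass formula}
The motivic form of Siegel's formula is due to Behrend and Dhillon \cite{BD07}. We include a proof, since we need an arbitrary determinant and a curve without rational points.

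\begin{prop}\label{mass}
For every $r\ge1$ and every line bundle $\cN$ on $C$,
\[
	(\lL-1)[\cB_C(r,\cN)]=\prod_{k=2}^rZ_C(\lL^{-k}).
\]
\end{prop}
\begin{proof}
For $r=1$ the stack is $B\Gm$. Let $r\ge2$, and assume the formula in rank $r-1$ for all determinants. Fix $m\ge1$, and let $\cU\subset\cB_C(r,\cN)$ be the open substack of finite type where $\delta\le m$. Tensoring with a line bundle does not change the class. So we may assume that $e=\deg\cN>2m+1$, and that $H^1(W(-D))=0$ for all $W\in\cU$ and all effective $D$ of degree at most $m+1$.

Let $\cP$ be the stack of pairs $(W,s)$ with $W\in\cB_C(r,\cN)$ and $s$ a nowhere vanishing section. The map $(W,s)\mapsto W/s\fO$ makes $\cP$ a vector bundle stack of relative dimension $e$ over $\cB_C(r-1,\cN)$. Thus
\begin{equation}\label{P1}
	[\cP]=\lL^e[\cB_C(r-1,\cN)].
\end{equation}
We compute $[\cP]$ a second time, modulo $F_{e-m-2}$.

First we discard the bundles outside $\cU$. Over a locus where the Harder--Narasimhan type and $h^1$ are constant, $\cP$ has dimension at most $e-1-(\delta-h^1)$. Suppose that $h^1(W)>0$, and let $Q$ be the quotient formed by the factors of slope $\le0$. Then $h^1(W)\le\rk Q-\deg Q$, and (\ref{codim}) gives
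\[
	\delta(W)-h^1(W)\ge(e-1)\rk Q-(r-1)\deg Q\ge e-1.
\]
So $\delta-h^1>m$ everywhere outside $\cU$, and $[\cP]\equiv[\cP|_\cU]$.

Next we sieve. Let $\mathbf j=(j_1,\ldots,j_l)$ be a possibly empty sequence of positive integers with sum $|\mathbf j|\le m+1$. Let $\cH_{\mathbf j}$ parametrize bundles $W\in\cU$, divisors $D_i\in\Sym^{j_i}C$, and nonzero sections $s$ of $W$ vanishing on $D_1+\cdots+D_l$. It is the complement of the zero section in a vector bundle, so
\[
	[\cH_{\mathbf j}]=[\cU]\,(\lL^{e-r|\mathbf j|}-1)\prod_i[\Sym^{j_i}C].
\]
The maps $\cH_{\mathbf j}\to\cH_\emptyset$ are quasi-finite. Stratify $\cH_\emptyset$ by the degree $z$ of the divisor of zeros of $s$, and consider
\[
	\Sigma=\sum_{|\mathbf j|\le m}(-1)^l[\cH_{\mathbf j}].
\]
The stratum $z=0$ contributes $[\cP|_\cU]$. Over a stratum with $0<z\le m$, forgetting the last divisor matches the tuples with $|\mathbf j|=z$ bijectively with those with $|\mathbf j|<z$. The signs are opposite, so such a stratum contributes zero. The locus $z>m$ is the image of $\cH_{(m+1)}$, so its dimension is at most $e-1-(r-1)(m+1)\le e-m-2$. Hence $[\cP]\equiv\Sigma$.

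On the other hand, $\sum_{\mathbf j}(-1)^lT^{|\mathbf j|}\prod_i[\Sym^{j_i}C]=Z_C(T)^{-1}$. The terms with $|\mathbf j|>m$ lie in $F_{-m-1}$ at $T=\lL^{-r}$. The summands $-1$ in the formula for $[\cH_{\mathbf j}]$ contribute an element of $F_{m-1}\subset F_{e-m-2}$ to $\Sigma$. Therefore
\[
	[\cP]\equiv\lL^e[\cU]\,Z_C(\lL^{-r})^{-1}\equiv\lL^e[\cB_C(r,\cN)]\,Z_C(\lL^{-r})^{-1}\pmod{F_{e-m-2}}.
\]
Compare this with (\ref{P1}), divide by $\lL^e$, and let $m$ tend to infinity.
\end{proof}

\begin{cor}\label{limit}
If $k\ge1$ divides both $r$ and $\deg\cN$, then
\[
	(\lL-1)[\cB^{ss}_C(r,\cN)]\equiv\zeta([C])\pmod{F_{-k}}.
\]
\end{cor}
\begin{proof}
The number $\chi(Q,W)$ in (\ref{codim}) is divisible by $k$, so the unstable locus has codimension at least $k$. The factors $Z_C(\lL^{-j})$ with $j>r$ are congruent to $1$ modulo $F_{-r}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:curves}}
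We may take $d>0$. The curve $\hat C=\Pic^d(C)$ is a fine moduli space, and the universal line bundle defines an equivalence
\[
	\Phi:D^b(C)\to D^b(\hat C)
\]
\cite{Bri98,AKW17}. The object $V=\Phi(\fO_C)$ is a geometrically stable bundle of rank $d$. Over an algebraically closed field, $\Phi$ identifies the semistable bundles of degree zero with the semistable bundles having the slope of $V$ \cite[Chapter~14]{Pol03}. Over such a field, fixing the rank and determinant of a bundle amounts to fixing its class in $K$-theory. Hence $\Phi$ induces isomorphisms of smooth stacks
\[
	\cB^{ss}_C(k,\fO_C)\simeq\cB^{ss}_{\hat C}\bigl(kd,(\det V)^{\otimes k}\bigr),\qquad k\ge1.
\]
By Corollary~\ref{limit}, $\zeta([C])\equiv\zeta([\hat C])$ modulo $F_{-k}$ for every $k$. Thus $\zeta([C]-[\hat C])=1$, and Lemma~\ref{log} applies.\qed

\subsection{Application to surfaces}
\begin{cor}\label{cor:surfaces}
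Let $X\to B$ be a relatively minimal complex elliptic surface and $d$ prime to its index. Then $[X]=[J^d(X)]$ in $\hM_\C$. Consequently, derived equivalent smooth projective complex surfaces which are neither K3 nor abelian have the same class in $\hM_\C$.
\end{cor}
\begin{proof}
We apply Lemma~\ref{spread}. The generic fibers have the same class by Theorem~\ref{thm:curves}. At a closed point, the local torsors defined by $X$ and $J^d(X)$ generate the same cyclic group. If this group is trivial, the fibers are isomorphic. Otherwise both are multiple fibers of the same type ${}_mI_k$. Their class is $k\lL$ when $k>0$. When $k=0$, both reduced fibers are the quotient of the fiber of the Jacobian by the same cyclic subgroup.

By \cite{BM01,Kaw02}, a pair of non-isomorphic derived equivalent surfaces, neither K3 nor abelian, has the form $X$, $J^d(X)$ as above. This gives the second assertion.
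\end{proof}

\begin{proof}[Proof of part (1) of the Main Theorem]
We have $\hat R\simeq J^d(R)$ for some elliptic fibration and some $d$ prime to its index. This is \cite[Theorem~1.2]{MS24} in Picard number two, and Theorem~\ref{thm:DE}(1) otherwise. Now apply Corollaries~\ref{cor:cremona} and~\ref{cor:surfaces}.
\end{proof}

\section{Partners that are not relative Jacobians}\label{sect:content}
The following formula reduces an arbitrary index to prime powers.

\begin{thm}\label{thm:IE}
Let $E$ be an elliptic curve over $K$, and let $\gamma_1,\gamma_2\in H^1(K,E)$ have coprime orders. Let $C_1$, $C_2$ and $C$ be the torsors with classes $\gamma_1$, $\gamma_2$ and $\gamma_1+\gamma_2$. Then
\[
	[C]+[E]=[C_1]+[C_2]\quad\text{in }\hM_K^\Q.
\]
\end{thm}

The formula is evident over any extension of $K$ that splits $\gamma_1$ or $\gamma_2$. We first show that, for Brauer classes in place of torsors, an identity may be checked over such extensions. The mass formula then converts the torsors into Brauer classes.

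\subsection{Relations from tori}
A finite group is \emph{hypo-elementary} if, for some prime $p$, it has a normal $p$-subgroup with cyclic quotient. The next lemma uses isomorphisms of tori coming from permutation lattices. Ganz \cite{Gan26} obtained relations in the Grothendieck ring in this way; see also \cite[\S2]{BL26}.

\begin{lemma}\label{unit}
Let $L/K$ be a finite Galois extension with group $G$. The sum $\sum_H[\Spec L^H]$ over the hypo-elementary subgroups $H\subset G$ is a unit in $\hM_K^\Q$.
\end{lemma}
\begin{proof}
Regarding finite $G$-sets as \'etale $K$-schemes gives a homomorphism from the Burnside ring $B(G)$ to $\M_K$. The torus with character lattice $\Z[X]$ has class $\lL^{|X|}Z_X(\lL^{-1})^{-1}$ \cite{Rok11}. So if $\Z[X]\simeq\Z[Y]$ as $G$-modules, then $Z_x(\lL^{-2})=1$ for $x=\lL([X]-[Y])$. Lemma~\ref{log} gives $[X]=[Y]$ in $\hM_K$.

Suppose only that $|X^H|=|Y^H|$ for all hypo-elementary $H$. By Conlon's theorem \cite{Con68}, \cite[\S81]{CR87}, we have $\Z_p[X]\simeq\Z_p[Y]$ for every $p$. It follows that $\Z[X]^k\simeq\Z[Y]^k$ for some $k\ge1$ \cite{Jac68}. Thus $[X]=[Y]$ in $\hM_K^\Q$.

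The fixed point counts identify $B(G)\otimes\Q$ with a product of copies of $\Q$, one for each conjugacy class of subgroups. We have shown that its map to $\hM^\Q_K$ factors through the product over the hypo-elementary classes. There the element $\sum_H[G/H]$ has positive coordinates, so it is a unit.
\end{proof}

\begin{prop}\label{descent}
Let $D$ be a finite \'etale $K$-scheme, and let $\beta_1,\beta_2\in\Br(D)$ have coprime orders. Suppose that $x\in\hM^\Q_K$ vanishes in $\hM^\Q_{K'}$ for every finite extension $K'/K$ such that $\beta_1$ or $\beta_2$ vanishes on $D_{K'}$. Then $x=0$.
\end{prop}
\begin{proof}
Call an algebraic extension of $K$ \emph{good} if it splits $\beta_1$ or $\beta_2$ in this sense. For a finite good $K'$ we have $[\Spec K']\,x=0$, as we see by regarding $K'$-varieties as $K$-varieties. By Lemma~\ref{unit}, it suffices to find a finite Galois extension $L/K$ such that $L^H$ is good for every hypo-elementary $H\subset\Gal(L/K)$.

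Suppose there is none. For each $L$, the hypo-elementary subgroups whose fixed field is not good form a nonempty finite set. These sets form an inverse system as $L$ grows. A point of the limit is a closed subgroup $\mathbf H\subset\Gal(\bar K/K)$ all of whose finite quotients are hypo-elementary, and whose fixed field $K_\infty$ is not good.

A hypo-elementary group has cyclic Sylow subgroups at all primes but at most one. So there is a prime $p$ such that the Sylow $\ell$-subgroup of $\mathbf H$ is procyclic for every $\ell\ne p$. It is also torsion free by the Artin--Schreier theorem, since $\sqrt{-1}\in K$. Hence $\mathbf H$ has $\ell$-cohomological dimension at most one for $\ell\ne p$. The Brauer group of each finite extension of $K_\infty$ is therefore $p$-primary. One of the $\beta_i$ has order prime to $p$, so $K_\infty$ is good, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:IE}}
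Let $Y$ be the torsor with class $\gamma\in H^1(K,E)$. Let $\alpha(\gamma)\in\Br(E)$ be the obstruction to a universal line bundle on $Y\times\Pic^0(Y)=Y\times E$. Up to sign, $\alpha$ is the Hochschild--Serre isomorphism from $H^1(K,E)$ onto the group of Brauer classes trivial at the origin. In particular it is additive.

The twisted universal bundle gives an equivalence between $D^b(Y)$ and the derived category of $\alpha(\gamma)$-twisted sheaves on $E$ \cite{Cal00,AKW17,RR}. Over $\bar K$ this is the usual Fourier transform. Up to a shift, it therefore identifies semistable bundles of degree zero and rank $r$ with twisted torsion sheaves of length $r$. Taking the support divisor gives a morphism
\[
	\cS_\gamma:=\cB_Y^{ss}(r,\fO_Y)\longrightarrow P:=|r\cdot0|\subset\Sym^rE.
\]
The target does not depend on $\gamma$.

Let $b\in P$ be a scheme point and $D\subset E_{K(b)}$ the reduced support of its divisor. The fiber $(\cS_\gamma)_b$ is determined by the restriction of the gerbe to a finite thickening of $D$, and such a thickening has the same Brauer group as $D$. Hence the fiber depends, up to isomorphism, only on $\alpha(\gamma)|_D$. The same holds after any extension of $K(b)$.

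Put $\beta_i=\alpha(\gamma_i)|_D$. The class
\[
	[(\cS_{\gamma_1+\gamma_2})_b]+[(\cS_0)_b]-[(\cS_{\gamma_1})_b]-[(\cS_{\gamma_2})_b]
\]
vanishes over any extension splitting $\beta_1$ or $\beta_2$, because its terms cancel in pairs. By Proposition~\ref{descent} it is zero. Lemma~\ref{spread} then gives
\begin{equation}\label{sum}
	[\cS_{\gamma_1+\gamma_2}]+[\cS_0]=[\cS_{\gamma_1}]+[\cS_{\gamma_2}]\quad\text{in }\hM_K^\Q.
\end{equation}

Now take a scheme point of $P\times P$. Over its residue field we have two divisors $b,b'$ with reduced supports $D,D'$. Put $\beta_i=\alpha(\gamma_i)|_{D\sqcup D'}$ and consider
\[
	\bigl([(\cS_{\gamma_1})_b]-[(\cS_0)_b]\bigr)\bigl([(\cS_{\gamma_2})_{b'}]-[(\cS_0)_{b'}]\bigr).
\]
The $i$-th factor vanishes over any extension splitting $\beta_i$. The same two results give
\begin{equation}\label{product}
	\bigl([\cS_{\gamma_1}]-[\cS_0]\bigr)\bigl([\cS_{\gamma_2}]-[\cS_0]\bigr)=0.
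\end{equation}

Together, (\ref{sum}) and (\ref{product}) imply $[\cS_{\gamma_1+\gamma_2}][\cS_0]=[\cS_{\gamma_1}][\cS_{\gamma_2}]$. Multiply by $(\lL-1)^2$ and let $r$ tend to infinity. Corollary~\ref{limit} yields
\[
	\zeta([C])\,\zeta([E])=\zeta([C_1])\,\zeta([C_2]).
\]
The theorem follows from Lemma~\ref{log} applied to $[C]+[E]-[C_1]-[C_2]$.\qed

\subsection{Proof of part (2) of the Main Theorem}
We argue by induction on the index $t$ of an elliptic fibration on $R$. The content $n(R)$ divides all intersection numbers on $\NS(R)$, so it divides $t$. If $t$ is one or a prime power, part (1) applies.

Otherwise write $t=t_1t_2$ with $t_1,t_2>1$ coprime. Choose integers $d_1+d_2=1$ with $t_2\mid d_1$ and $t_1\mid d_2$. If $\gamma$ is the class of the generic fiber, then $\gamma=d_1\gamma+d_2\gamma$, and $d_i\gamma$ has order $t_i$.

An elliptic K3 surface has no multiple fibers. So all the surfaces $J^d(R)$ are isomorphic \'etale locally over $\lP^1$, and they have isomorphic closed fibers. Theorem~\ref{thm:IE} and Lemma~\ref{spread} give
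\[
	[R]=[J^{d_1}(R)]+[J^{d_2}(R)]-[J^0(R)]\quad\text{in }\hM_\C^\Q.
\]
Give $\hat R$ the fibration of Theorem~\ref{thm:DE}(2). It also has index $t$, so
\[
	[\hat R]=[J^{d_1}(\hat R)]+[J^{d_2}(\hat R)]-[J^0(\hat R)].
\]
Corresponding terms on the right are derived equivalent K3 surfaces with the same Picard number as $R$. They carry elliptic fibrations of indices $t_1$, $t_2$ and $1$, so their classes agree by induction. Hence $[R]=[\hat R]$ in $\hM^\Q_\C$.\qed

\end{document}
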